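\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\sfs}{\mathsf{s}}
\newcommand{\sfn}{\mathsf{n}}
\newcommand{\sft}{\mathsf{t}}
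\newcommand{\sfm}{\mathsf{m}}
\newcommand{\sfe}{\mathsf{e}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rec}{rec}

\begin{document}

\title{Higher genus string topology from local intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed oriented smooth manifold, with no condition on the fundamental group, we construct an $IBL_\infty$-structure on the real $S^1$-equivariant chains of the free loop space modulo constant loops. It induces the string bracket and cobracket on homology. All of its operations come from one local solution of a master equation, whose leading term is the intersection pairing and whose disc part is a pre-Calabi--Yau lift of that pairing. This establishes a de Rham form of the $IBL_\infty$ part of a conjecture of Rivera and Takeda. The obstructions in higher genus are shown to vanish by deforming the manifold to its tangent bundle and then passing to the universal bundle.
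\end{abstract}

\maketitle

\section{Introduction}

This article constructs the operations of equivariant string topology at the chain level, in all arities and genera, for an arbitrary closed oriented smooth manifold $M$ of dimension $n\ge1$. Rivera and Takeda \cite{RT} recovered the Chas--Sullivan product \cite{CS1} and the Goresky--Hingston coproduct \cite{GH} from a \emph{local homotopy pairing}, the first term of a pre-Calabi--Yau structure lifting the intersection pairing. They conjectured that a local lift in all arities governs the homotopy involutive Lie bialgebra ($IBL_\infty$) structure on the equivariant chains of the free loop space $LM$ modulo constant loops. We prove this over $\R$ in a de Rham model. We construct the lift, complete it by local terms indexed by surfaces other than discs, and derive the $IBL_\infty$-structure from the result.

The construction has two ingredients:
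\begin{enumerate}
\item a chain model for collections of unbased loops, in which integration along a constant loop vanishes identically, and
\item a dg Lie algebra of local operators, which cut a collection of loops at several nearby points and reconnect the ends by short paths.
\end{enumerate}

The model in (1) is the subject of Section~\ref{sec:model}. It is a commutative dg algebra $\cA=\bigoplus_l\cA_l$, where $l$ counts loops. The Lie algebra in (2) is defined in Sections~\ref{sec:diagrams} and~\ref{sec:locality}. Its elements depend on a scale $\tau\in(0,1]$ and are graded by a weight $r\ge1$. One may picture an operator of weight $r$ with $m$ cuts as a small connected surface of Euler characteristic $m-r$, glued to the loops along $m$ boundary intervals. A Thom form of the diagonal gives a cycle $\theta$ of weight one. A \emph{local lift} of the intersection pairing is a Maurer--Cartan element $a=a_1+a_2+\cdots$ with $a_1$ homologous to $\theta$. Keeping only discs gives the notion of a \emph{local pre-Calabi--Yau lift}. See Definition~\ref{def:lift} and Theorem~\ref{thm:lift} for the precise form of our first result.

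\begin{theorem}\label{thm:A}
The intersection pairing of $M$ has a local pre-Calabi--Yau lift, unique up to gauge equivalence, and every such lift is the disc part of a local lift. One universal choice in each dimension determines a gauge class of local lifts for every $M$, and these classes are preserved by orientation-preserving diffeomorphisms.
\end{theorem}

For discs the obstruction groups vanish for degree reasons. For other surfaces they need not vanish, so an argument by acyclic models does not suffice. Instead we let $\tau$ tend to zero, which replaces $M$ by its tangent bundle, and solve the problem over $BSO(n)$. For odd $n$ the universal obstructions lie in odd-degree cohomology, which is zero. For even $n$ they are annihilated by powers of the Euler class, which is not a zero divisor.

Put $W=\cA_1$, and let $\widehat\cA=\prod_{j,l\ge0}\hbar^j\cA_l$ with $\hbar$ of degree $2(n-3)$.

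\begin{theorem}\label{thm:B}
Let $a$ be a local lift of the intersection pairing of $M$, and fix $\tau\in(0,1]$.
\begin{enumerate}
\item \emph{(Proposition~\ref{prop:model})} The homology of $W$ is $H_*^{S^1}(LM,M;\R)$, with degrees raised by $n-3$, and multiplication $\Sym W\to\cA$ is a quasi-isomorphism.
\item \emph{(Proposition~\ref{prop:operator})} The lift defines an operator $D=\partial+\sum_{r\ge1}\hat a_r$ on $\widehat\cA$ with $D^2=0$, whose coefficient of $\hbar^j$ is a differential operator of order at most $j+1$. The term $\hat a_r$ is an integral of reconnections at no more than $r+1$ points, each reconnection taking place in a ball of radius $C_r\tau$, with $C_r$ independent of $\tau$.
\item \emph{(Proposition~\ref{prop:transfer})} There is an $IBL_\infty$-structure $\{\fp_{k,l,g}\}$ of degree $n-3$ on $W$, together with an extension of $\Sym W\to\cA$ to a morphism intertwining $\hat\fp$ and $D$. Its isomorphism class depends only on the gauge class of $a$.
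\item \emph{(Theorem~\ref{thm:comparison})} On homology, $\fp_{2,1,0}$ and $\fp_{1,2,0}$ are the string bracket and cobracket obtained from the Chas--Sullivan product and the Goresky--Hingston coproduct.
\end{enumerate}
\end{theorem}

Part (2) carries the content: an involutive Lie bialgebra can always be extended by zero to an abstract $IBL_\infty$-algebra, whereas here every higher operation is produced by local intersections.

The involutive Lie bialgebra on homology is due to Chas and Sullivan \cite{CS2}. The expectation of a chain-level version goes back to Sullivan \cite{Su}, who announced a solution of a closely related master equation and sketched a construction using compactified moduli spaces. He refers for details to a paper with Chas that, to our knowledge, has not appeared. Such a structure is called for in symplectic field theory \cite{CL}, and its algebra was developed in \cite{CFL}. Naef and Willwacher \cite{NW} and Cieliebak and Volkov \cite{CV} compare string topology with $IBL_\infty$-structures on cyclic complexes built from $H^*(M)$. These complexes compute equivariant loop homology relative to a point when $M$ is simply connected, but not in general. The models of Irie \cite{Ir} and Wang \cite{Wa} allow any fundamental group and treat operations with one output.

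Several of our tools are borrowed. The chains combine Chen's plots \cite{Ch} and Irie's de Rham chains with the bivariant formalism of \cite{FM}. The scanning operator is a geometric version of the one in \cite{RT}. Obstruction theory with operations of shrinking support, and the contrast between trees and general graphs, appear in Johnson-Freyd's work on Frobenius algebras \cite{JF}. The odd trace used for signs is familiar from \cite{Ba}. Detecting obstructions in an abelian Lie algebra is a standard device \cite{IM}, and our use of the Euler class is close to the localization argument of \cite{KW}.

The results of \cite{RT} allow any coefficient ring, and their two operations are defined for homology manifolds. We do not obtain the higher operations in that generality, nor do we express them on the simplicial coHochschild complex. We also do not claim that the extension of a pre-Calabi--Yau lift beyond discs is unique.

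\subsection*{Notation and conventions}
Coefficients are real, differentials have degree $-1$, and signs follow the Koszul rule. We write $S_*$ for smooth singular chains, $\Omega$ for differential forms, and $N_h$ for the Borel construction of an $S^1$-space $N$. Our dg Lie algebras have the form $\fg=\prod_{r\ge1}\fg_r$, with the differential preserving weights and the bracket adding them. A Maurer--Cartan element is a solution of $\bd a+\frac12[a,a]=0$ of degree $-1$. We use the Goldman--Millson theorem in the following form \cite{DR}: a weight-preserving morphism that is a quasi-isomorphism in each weight induces a bijection on gauge classes of Maurer--Cartan elements.

\section{Modeling loops modulo constant loops}\label{sec:model}

We begin with a chain theory in which cap products and fibre integration obey their usual identities strictly.

\subsection{Relative de Rham chains}
A \emph{smooth space} $X$ is a sheaf of sets on manifolds with corners. Its sections are called \emph{plots} and are written $U\to X$. A form on $X$ is a family of forms on its plots, compatible with pullback. A subspace is open if its preimage under each plot is open. Quotients are taken as sheaves, so a plot of $X/G$ lifts locally, and two lifts differ locally by a smooth map to $G$.

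\begin{definition}
Let $X\to Y$ be a map of smooth spaces. A \emph{relative chain} $\kappa\in C(X/Y)$ assigns to each plot $U\to Y$, naturally in $U$, a linear map $\Omega(U\times_YX)\to\Omega(U)$. We require that locally on each plot $U$ the pullback of $\kappa$ be a finite sum of \emph{elementary chains}
\[ f\longmapsto\int_Q\eta\wedge\varphi^*f, \]
where $Q$ is a cube, $\eta\in\Omega(Q\times U)$, and $\varphi\colon Q\times U\to U\times_YX$ is a map over $U$. The degree is $\dim Q-\deg\eta$ and the differential is $\partial\kappa=[d,\kappa]$. We put $C(X)=C(X/\mathrm{pt})$.
\end{definition}

Stokes' theorem shows that $\partial\kappa$ is a chain; in particular $\partial[0,1]=\{1\}-\{0\}$. We have $C(Y/Y)=\Omega(Y)$, negatively graded, and smooth singular simplices define chains. Since a chain is an operator, it is unchanged by subdividing $Q$. It vanishes if $\varphi$ and $\eta$ are pulled back along a projection of $Q$ to a cube of lower dimension.

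Chains pull back along maps $Y'\to Y$ and push forward along maps over $Y$. There is an associative product
\[ C(X/Y)\otimes C(Y/Z)\to C(X/Z),\qquad \kappa\kappa'=(-1)^{|\kappa||\kappa'|}\kappa'\circ\kappa. \]
To see that $\kappa\kappa'$ is locally elementary, subdivide the cubes of $\kappa'$ and shrink $U$ until $\kappa$ is a sum of elementary chains over each piece. The product commutes with pullback and pushforward, and $\partial$ is a derivation of it. By Fubini's theorem, the resulting fibre product of chains over a common base is graded commutative.

We use two homotopy formulas. First, maps that are homotopic over $Y$ induce chain homotopic pushforwards, by taking the product with $[0,1]$. Second, pullback
\begin{equation}\label{eq:cylinder}
C(X/Y)\to C\big(X\times[0,1]\,/\,Y\times[0,1]\big)
\end{equation}
is homotopy inverse to restriction to $\tau=0$, where $\tau$ is the interval coordinate. The homotopy pulls back along $(s,\tau)\mapsto s\tau$ and integrates over $s\in[0,1]$. It preserves the chains that vanish for small $\tau$.

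\subsection{Unbased Moore loops}
A family of Moore paths in a manifold, parametrized by $U$, is a plot if locally it has a \emph{presentation} as a concatenation of finitely many \emph{pieces}
\[ t\mapsto\gamma(u,t),\qquad 0\le t\le\ell(u). \]
Here the duration $\ell\ge0$ is smooth, and $\gamma$ is smooth near $\{0\le t\le\ell(u)\}\subset U\times\R$.

Let $L$ be the space of pairs $(T,\gamma)$ with $T>0$ and $\gamma\colon\R/\Z\to M$ piecewise smooth. Its plots are obtained locally from plots of closed Moore paths of positive duration $T$, by rescaling the parameter and rotating it by a smooth function on $U$. Put $\Sigma=L/S^1$. Let $V_l$ be the quotient of $C(\Sigma^l)$ by the span of those elementary chains on which one of the $l$ factors takes values in constant loops.

\begin{proposition}\label{prop:model}
There is an isomorphism $H_*(V_1)\cong H_*^{S^1}(LM,M)$, and the cross product $V_1^{\otimes l}\to V_l$ is a quasi-isomorphism.
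\end{proposition}

\begin{proof}
Fix $l\ge1$. For a pair $X_0\subset X$, let $F(X)$ be the quotient of $C(\Sigma^{l-1}\times X)$ by the elementary chains that map into $X_0$ or on which one of the first $l-1$ loops is constant. An open subspace $O$ is paired with $O\cap X_0$. The functor $F$ is invariant under homotopies of pairs.

If $\chi$ is a smooth function supported in $O$, multiplication by $\chi$ defines a linear map $F(X)\to F(O)$. Indeed, forms on $O$ extend by zero after multiplication by $\chi$, and cubes can be subdivided. For the open sets used below, every compact family in $O$ lies in $\{\chi=1\}$ for some such $\chi$. Hence $F(O)\to F(X)$ is injective and $F(O)\cap F(O')=F(O\cap O')$. Subdivision gives $F(O)+F(O')=F(O\cup O')$. Thus $F$ has Mayer--Vietoris sequences, and it preserves increasing unions by compactness.

\emph{Step 1.} For $O\subset\R^q$ open and $X_0=\varnothing$, the map $V_{l-1}\otimes S_*(O)\to F(O)$ is a quasi-isomorphism. This follows for convex sets by homotopy invariance, for their finite unions by Mayer--Vietoris, and in general by exhaustion.

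\emph{Step 2.} Let $N$ be an $S^1$-manifold with fixed set $N_0$, and take $X_0=N_0$. We claim that
\begin{equation}\label{eq:borel}
V_{l-1}\otimes S_*\big(N_h,(N_0)_h\big)\to F(N/S^1)
\end{equation}
is a quasi-isomorphism. Suppose first that $N=S^1\times_HO$, where $H$ is finite and $O$ is an invariant open set in a representation. Forms on $O/H$ are the invariant forms on $O$, and plots lift locally, so $F(N/S^1)=F(O)_H$. Also $H_*(N_h)=H_*(O)_H$, so Step~1 applies. Invariant open subsets of such tubes are again tubes. The slice theorem, Mayer--Vietoris and exhaustion therefore settle the case $N_0=\varnothing$. In general, cover $N$ by $N-N_0$ and an invariant tubular neighbourhood of $N_0$. On the latter both sides are acyclic.

\emph{Step 3.} Embed $M$ in a Euclidean space, with tubular neighbourhood $\cN$ of radius $\varepsilon$ and nearest point projection $\pi$. Let $L_K$ be the $S^1$-manifold of trigonometric polynomials of degree at most $K$ with values in $\cN$. Its fixed set is $\cN$. Define $j\colon L_K\to L$ by $j(p)=(1,\pi p)$.

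Let $P_K$ denote Fourier truncation and put $\nu_K(\gamma)=\|\gamma'-(P_K\gamma)'\|^2_{L^2}$. The energy and the Fourier coefficients are smooth on plots of $L$, so $\nu_K$ is a smooth function on $\Sigma$. It decreases to zero as $K$ grows, and $\|\gamma-P_K\gamma\|_\infty^2\le\nu_K(\gamma)$. The open sets $\Sigma_K=\{\nu_K<\varepsilon^2\}$ therefore exhaust $\Sigma$, and $P_K$ maps $\Sigma_K$ to $L_K/S^1$.

The homotopy $\pi((1-s)\gamma+sP_K\gamma)$, with duration $(1-s)T+s$, joins the inclusion $\Sigma_K\subset\Sigma$ to $jP_K$. Conversely, on a relatively compact invariant open subset of $L_K$, the map $P_{K'}j$ is linearly homotopic to the inclusion into $L_{K'}$ for all large $K'$. These homotopies are equivariant and preserve constant loops. The first shows that $\varinjlim_KF(L_K/S^1)\to V_l$ is surjective on homology, and the second that it is injective.

Finally, Fej\'er sums converge uniformly on compact families of continuous loops, so
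\[ \varinjlim_KH_*^{S^1}(L_K,\cN)=H_*^{S^1}(L\cN,\cN)=H_*^{S^1}(LM,M). \]
Now \eqref{eq:borel} for $l=1$ gives the first assertion. For general $l$ it shows that $V_{l-1}\otimes V_1\to V_l$ is a quasi-isomorphism, which gives the second.
\end{proof}

\section{Reconnection operators}\label{sec:diagrams}

We need operators on $M$, translation-invariant operators on the fibres of a vector bundle, and families interpolating between the two. To treat them together, fix a Lie groupoid $\cG$ with compact base, possibly with boundary. The examples are the pair groupoid $M\times M$, a vector bundle under fibrewise addition, and the tangent groupoid of Section~\ref{sec:locality}.

\subsection{Diagrams}
A \emph{diagram} $\Gamma$ is a closed oriented one-manifold with two disjoint finite sets of distinguished points: a set $J$ of \emph{inputs} and a set $I$ of labelled \emph{marked points}. Isomorphisms are taken up to isotopy; they preserve the labels and may permute the inputs. The components of $\Gamma-J$ are called \emph{arcs} or \emph{free circles}, according to their topology.

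A \emph{realization} of $\Gamma$ assigns a Moore path to each interval between consecutive distinguished points, with matching endpoints, and an unbased Moore loop to each component without distinguished points. All of these lie in one source fibre of $\cG$, and realizations are taken modulo right translation. Free circles and arcs between distinct inputs must have positive duration. Realizations form a smooth space $X_\Gamma$, with plots as above.

Evaluation at the inputs maps $X_\Gamma$ to the manifold $\cG^{[J]}$ of $J$-tuples in a source fibre modulo right translation. Translating one input to the unit identifies $\cG^{[J]}$ with the $(|J|-1)$-fold fibre power of the source map. For the pair groupoid, realizations are just maps to $M$ and $\cG^{[J]}=M^J$. Only in that case do we allow $J=\varnothing$.

To \emph{reconnect} at two points $p,q$ is to join the strand arriving at $p$ to the strand leaving $q$, and the strand arriving at $q$ to the strand leaving $p$. This lowers the number of components by one if $p$ and $q$ lie on different components, and raises it by one otherwise.

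\subsubsection{Signs}
Let $\Lambda=\R$ if $n$ is odd. If $n$ is even, let $\Lambda$ be the superalgebra with one odd generator $\xi$ and the relation $\xi^2=\frac12$. In both cases $\Lambda/[\Lambda,\Lambda]$ is a line of parity $n-3$. Define
\[ \fo(\Gamma)\subset\bigotimes_{\text{arcs}}\Lambda\ \otimes\bigotimes_{\text{free circles}}\Lambda/[\Lambda,\Lambda] \]
to be the subspace of \emph{balanced} decorations. This means that, at each input, multiplying an element of $\Lambda$ onto the end of the arriving arc has the same effect as multiplying it onto the start of the leaving arc. When arcs are joined, their decorations are multiplied.

Attach an odd variable $\epsilon_j$ to each input, write $\epsilon_J$ for their product in some order, and set
\[ \cU(I)=\bigoplus_{[\Gamma]}\Big(C(X_\Gamma/\cG^{[J]})\otimes\fo(\Gamma)\otimes\R\epsilon_J\Big)_{\Aut\Gamma},\qquad \cU=\cU(\varnothing). \]
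The sum runs over diagrams with marked points $I$. The groups $\Aut\Gamma$ are finite, and signs are governed by total parity.

\subsubsection{Collisions}
For distinct inputs $i,j$, let $c_{ij}$ restrict a chain to the locus where these inputs coincide and then reconnect at $i,j$. The junction from the strand arriving at $j$ to the strand leaving $i$ becomes an input, with variable $\epsilon_{ij}$. The other junction is forgotten. Balance at $i$ and $j$ implies balance at the new input. Put
\begin{equation}\label{eq:delta}
\delta=\sum_{i\ne j}c_{ij}\,\epsilon_{ij}\,\partial_{\epsilon_j}\partial_{\epsilon_i}
=\frac12\sum_{i\ne j}(c_{ij}-c_{ji})\,\partial_{\epsilon_i}.
\end{equation}
In the second expression the new input is named $j$, and the summands for $(i,j)$ and $(j,i)$ are equal. Each collision of an ordered triple, or of two disjoint ordered pairs, occurs twice in $\delta^2$ with opposite signs. Since $\delta$ anticommutes with $\partial$, the operator $\bd=\partial+\delta$ is a differential.

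\subsection{The scanning operator}
For a new label $i$, define $\sfs_i\colon\cU(I)\to\cU(I\sqcup i)$ by integrating over all positions of a new marked point. Precisely, choose a local presentation of a plot $U\to X_\Gamma$. On each piece, marking the time $t=s\ell(u)$ gives a plot on $[0,1]\times U$. Sum the corresponding elementary chains with $\eta=1$.

The sum is independent of the presentation. On an open dense subset of $U$, the order relations among the break points of two presentations are locally constant. There the presentations have a common refinement, and the integrals agree by change of variables. By continuity they agree everywhere. We thus obtain a relative chain of degree one over $X_\Gamma$, and $\sfs_i$ is left multiplication by it.

Let $\sfn_i$ add a component of duration zero, decorated by $1$, which carries one new input and the marked point $i$. On chains this means pulling back along the projection that forgets the new input, adding the component, and multiplying on the left by the new odd variable. Put
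\[ \sft_i=\sfs_i+\sfn_i. \]
Finally, let $\iota^-_{ij}$ and $\iota^+_{ij}$ place $i$ immediately before and after a distinguished point $j$, separated from it by a path of duration zero.

\begin{proposition}\label{prop:scan}
The operators $\sft_i$ anticommute. They commute with $\iota^\pm_{jk}$ for marked points $j,k\ne i$, and on $\cU(I)$ we have
\[ [\bd,\sft_i]=\sum_{j\in I}(\iota^-_{ij}-\iota^+_{ij}). \]
\end{proposition}

\begin{proof}
Both $\sfs_i\sfs_j$ and $\sfs_j\sfs_i$ integrate over a square for each ordered pair of distinct pieces and over two triangles for each piece, with opposite orientations. Pieces of duration zero contribute nothing, so $\sfs_i$ anticommutes with $\sfn_j$ and commutes with $\iota^\pm_{jk}$. The corresponding relations for $\sfn_i$ are immediate.

Reconnection does not change the set of pieces, so $[\delta,\sfs_i]=0$. Also $[\partial,\sfn_i]=0$. In Stokes' formula the terms at undistinguished break points cancel in pairs, leaving
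\[ [\partial,\sfs_i]=\sum_{j\in I\sqcup J}(\iota^-_{ij}-\iota^+_{ij}). \]
Only collisions involving the new input $i'$ contribute to $[\delta,\sfn_i]$. The collision $c_{i'j}$ puts the marked point just after $j$, and $c_{ji'}$ puts it just before. Hence \eqref{eq:delta} gives $[\delta,\sfn_i]=\sum_{j\in J}(\iota^+_{ij}-\iota^-_{ij})$. Adding the two formulas proves the claim.
\end{proof}

\subsection{Composition}
Let $a=\kappa\,\epsilon_1\cdots\epsilon_m$, where $\kappa$ is a decorated chain, and let $x$ have marked points including $1,\dots,m$. Define $\rec_\kappa x$ as follows. Pull $\kappa$ back along evaluation at these marked points and multiply by $x$. Then reconnect each input $i$ of $\kappa$ with the marked point $i$ of $x$, forgetting both junctions.

To decorate the result, distribute the decoration of $x$ among the intervals into which it is cut, and multiply along the new arcs and circles. Two distributions differ by moving elements of $\Lambda$ across marked points, so they give the same result because $\kappa$ is balanced. Balance at the inputs of $x$ is preserved. So is the condition on durations: reconnecting with a component of duration zero changes no path, and every other reconnection inserts arcs of positive duration. Define
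\[ a\cdot x=\rec_\kappa\,\sft_1\cdots\sft_m\,x. \]
Thus each input of $a$ is either attached to $x$ or survives as an input of the product.

Call a chain \emph{degenerate} if it is locally a sum of elementary chains, on each of which some free circle is constant. Let $\cJ\subset\cU$ be spanned by the degenerate chains.

\begin{proposition}\label{prop:algebra}
The product makes $(\cU,\bd)$ an associative differential superalgebra, and $\cJ$ is a two-sided differential ideal.
\end{proposition}

\begin{proof}
The formula for $b\cdot x$ also makes sense when $b$ has marked points. A point of $b\cdot x$ lies on a piece of $b$ or on a piece of $x$. In $\sft_i(b\cdot x)$, the first case contributes $(\sfs_ib)\cdot x$. The second case and the term $\sfn_i(b\cdot x)$ together give $(\sfn_ib)\cdot x$, since reconnecting with the component added by $\sfn_i$ just leaves a marked point. Hence
\[ \sft_i(b\cdot x)=(\sft_ib)\cdot x. \]
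Reconnections at disjoint pairs of points commute and the product of chains is associative, so $\rec_\kappa(b\cdot x)=(\rec_\kappa b)\cdot x$ when the marked points lie on $b$. These two identities give $a\cdot(b\cdot x)=(a\cdot b)\cdot x$.

For $x\in\cU$, Proposition~\ref{prop:scan} gives
\[ \bd\,\sft_1\cdots\sft_mx=\sum_{i<j}(-1)^{i-1}(\iota^-_{ij}-\iota^+_{ij})\,\sft_1\cdots\widehat{\sft_i}\cdots\sft_mx+(-1)^m\sft_1\cdots\sft_m\bd x. \]
By the definitions, $\rec_\kappa\iota^-_{ij}=\rec_{c_{ij}\kappa}$, $\rec_\kappa\iota^+_{ij}=\rec_{c_{ji}\kappa}$ and $[\bd,\rec_\kappa]=\rec_{\partial\kappa}$. Comparing with \eqref{eq:delta} yields the Leibniz rule.

A constant free circle survives both differentials, and it survives a product unless it is scanned. Scanning it gives a plot independent of the scanning parameter, hence the zero chain. So $\cJ$ is a differential ideal.
\end{proof}

\subsection{The Lie algebra of connected operators}
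Let $\cK_\Gamma(\cG)$ be the complex of chains in $C(X_\Gamma/\cG^{[J]})$ with compact support in $\cG^{[J]}$, modulo those that are degenerate. Write $m(\Gamma)$ for the number of inputs and $c(\Gamma)$ for the number of components of $\Gamma$.

\begin{definition}
For $r\ge1$, let $\fg_r(\cG)\subset\cU/\cJ$ be spanned by the elements $\kappa\otimes z\otimes\epsilon_J$ with $\kappa\in\cK_\Gamma(\cG)$, such that
\begin{equation}\label{eq:weight}
m\ge1,\qquad r-(m+c-2)\in2\Z_{\ge0},\qquad |z|\equiv(n-3)r\pmod2.
\end{equation}
Give such an element the degree $|\kappa|+m+(n-3)r$, which lifts its parity. Put $\fg(\cG)=\prod_{r\ge1}\fg_r(\cG)$.
\end{definition}

Each weight involves finitely many diagrams, all with $m\le r+1$. The surface mentioned in the introduction has boundary $\Gamma$ and genus $(r-m-c+2)/2$.

\begin{proposition}
The commutator and $\bd$ make $\fg(\cG)$ a weight-graded dg Lie algebra.
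\end{proposition}

\begin{proof}
A collision lowers $m$ by one and changes $c$ by one, so it preserves \eqref{eq:weight}. Write $a\cdot b=\sum_{q\ge0}a\circ_qb$, where $q$ inputs of $a$ are attached to $b$. The product $\circ_0$ is graded commutative by Fubini's theorem, so only $q\ge1$ occurs in a commutator. The first reconnection merges two components, and thus
\[ m=m_a+m_b-q,\qquad c\le c_a+c_b+q-2, \]
with equality modulo two in the second relation. This gives \eqref{eq:weight} for the sum of the weights.

For the supports, translate an input of $b$ to the unit. The realizations in $b$ can be taken to stay in a compact subset of $\cG$. One input of $a$ lies in this subset, and the others differ from it by elements of a compact subset of $\cG$. So $a\circ_qb$ has compact support.
\end{proof}

We filter $\fg_r$ by the number of inputs. The quotient $\gr_m\fg_r$ has differential $\partial$. By \eqref{eq:cylinder} and this finite filtration, pullback $\fg(\cG)\to\fg(\cG\times[0,1])$ is a quasi-isomorphism. The Goldman--Millson theorem then has the following consequence.

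\begin{proposition}\label{prop:concordance}
The restrictions of a Maurer--Cartan element of $\fg(\cG\times[0,1])$ to the two ends are gauge equivalent.
\end{proposition}

\section{Locality}\label{sec:locality}

We compute the homology of the operators on a vector bundle, and then show that local operators on $M$ have the same homology as those on $TM$.

\subsection{Vector bundles}
Let $E\to B$ be a vector bundle over a compact base, so that $E^{[m]}\cong E^{\oplus(m-1)}$. The Lie algebra $\fg(E)$ is functorial under pullback of bundles. Let $\cK^{\mathrm{cx}}_\Gamma(E)\subset\cK_\Gamma(E)$ consist of the classes represented locally by elementary chains whose realizations lie in the convex hull of their inputs. Collisions and products preserve this condition, so it defines a dg Lie subalgebra $\fg^{\mathrm{cx}}(E)$.

\begin{proposition}\label{prop:flat}
If $\Gamma$ has a free circle, then $\cK_\Gamma(E)$ is contractible. Otherwise $\kappa\mapsto\kappa(1)$ is a homotopy equivalence $\cK_\Gamma(E)\to\Omega_c(E^{[m]})$. The same holds for $\cK^{\mathrm{cx}}_\Gamma(E)$, and the homotopies commute with pullback of bundles.
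\end{proposition}

\begin{proof}
Deform each arc linearly to the segment of constant speed between its endpoints, and each free circle linearly to the constant loop at the barycentre of the inputs. This is smooth on plots, because arcs between distinct inputs have positive duration. Then move all durations linearly to one. These homotopies deform $X_\Gamma$ over $E^{[m]}$ to a section. They preserve constant free circles and the convex hull condition. If there is a free circle, every chain on the section is degenerate.
\end{proof}

\subsection{The tangent groupoid}
The tangent groupoid \cite[II.5]{Co} is
\[ \TT M=\big(TM\times\{0\}\big)\sqcup\big(M\times M\times(0,1]\big), \]
with base $M\times[0,1]$. Choose a metric on $M$ and a number $\rho>0$ below the injectivity radius. The map
\[ \psi\colon TM\times[0,1]\to\TT M,\qquad \psi(v,0)=(v,0),\quad \psi(v,\tau)=(\exp_x\tau v,\,x,\,\tau)\quad(v\in T_xM), \]
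is smooth, preserves sources and units, and is an open embedding on $\{\tau|v|<\rho\}$. This determines the smooth structure, which is independent of the metric. Restriction to $\tau=0$ and to a fixed $\tau>0$ gives morphisms
\[ \fg(TM)\longleftarrow\fg(\TT M)\longrightarrow\fg(M\times M). \]

Elements of $\fg(\TT M)$ are our \emph{local operators}. The function $\operatorname{dist}(y,x)/\tau$ extends continuously to $\TT M$, so it is bounded on compact sets. Hence for each element of $\fg_r(\TT M)$ there is a constant $C$ such that every realization occurring at scale $\tau$ lies in a ball of radius $C\tau$.

\begin{proposition}\label{prop:tangent}
Restriction $\cK_\Gamma(\TT M)\to\cK_\Gamma(TM)$ is a quasi-isomorphism for every $\Gamma$ with $m\ge1$. Consequently $\fg(\TT M)\to\fg(TM)$ is a quasi-isomorphism on each $\gr_m\fg_r$ and in each weight.
\end{proposition}

\begin{proof}
Let $\cG$ be $\TT M$ or $TM\times[0,1]$, and let $\cK^+\subset\cK_\Gamma(\cG)$ consist of the classes that vanish for small $\tau$. Both groupoids are products over $(0,1]$, so the homotopy for \eqref{eq:cylinder} contracts $\cK^+$. For $TM\times[0,1]$, restriction to $\tau=0$ is a quasi-isomorphism by \eqref{eq:cylinder}. It therefore suffices to identify the two complexes of germs $\cK_\Gamma(\cG)/\cK^+$, compatibly with restriction to $\tau=0$.

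Translate one input to the unit. Then $X_\Gamma\to\cG^{[m]}$ depends only on the source map and the unit section. Multiplying $\psi^{-1}$ by a cutoff function of $\tau|v|$ gives a smooth map $\psi'\colon\TT M\to TM\times[0,1]$ that preserves sources and units and is inverse to $\psi$ on $\{\tau|v|<\rho/2\}$. Over the locus where all inputs lie in this set, $\psi$ and $\psi'$ define pushforwards of chains, and these preserve degenerate chains. A compactly supported chain is described by finitely many compact families of realizations. For small $\tau$ these families lie entirely in $\{\tau|v|<\rho/2\}$. The two pushforwards are therefore mutually inverse on germs.
\end{proof}

\section{Lifting the intersection pairing}\label{sec:lift}

\subsection{The leading term}
Let $\Gamma_2$ be a circle with two inputs. Decorate its arcs by $z=1$ if $n$ is odd and by $z=\xi_1-\xi_2$ if $n$ is even, where $\xi_i$ is the generator on the arc leaving $i$. This decoration is balanced, since $\xi_1z=-z\xi_2$ and $\xi_2z=-z\xi_1$.

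Choose a Thom form on $TM$ supported in $\{|v|<\rho\}$, and transport it by $\psi$ to a closed compactly supported $n$-form $\omega$ on $\TT M=(\TT M)^{[2]}$. After averaging, exchanging the inputs multiplies $\omega$ by $(-1)^n$. Near the support of $\omega$, the space $X_{\Gamma_2}$ has a section that realizes both arcs by the short geodesic, with duration one. Push $\omega$ forward along this section and set
\[ \theta=\tfrac12\,\omega\otimes z\otimes\epsilon_1\epsilon_2\in\fg_1(\TT M). \]
This expression is invariant under exchanging the inputs and has degree $-n+2+(n-3)=-1$. We have $\partial\theta=0$. Each collision creates a constant free circle, so $\bd\theta=0$. The same formula, with straight segments, defines a cycle in $\fg_1^{\mathrm{cx}}(E)$ for every oriented bundle $E$ of rank $n$. Its homology class does not depend on the Thom form.

The terms with $m\le r$ form a dg Lie ideal, because $m\le r+1$ always holds and a bracket has $m\le m_a+m_b-1$. Call the quotient $\fg^{\mathrm{disc}}$. Its part of weight $m-1$ consists of cyclically invariant families of paths $x_1\to x_2\to\dots\to x_m\to x_1$, and its bracket attaches one input of one family to a path of the other. This is the de Rham counterpart of the necklace bracket defining pre-Calabi--Yau structures \cite{KTV}. Cycles of weight one are the counterpart of the homotopy pairings of \cite{RT}.

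\begin{definition}\label{def:lift}
A \emph{local lift} of the intersection pairing is a Maurer--Cartan element of $\fg(\TT M)$ whose term of weight one is homologous to $\theta$. A \emph{local pre-Calabi--Yau lift} is such an element of $\fg^{\mathrm{disc}}(\TT M)$.
\end{definition}

\subsection{The universal solution}
Let $E_N\to B_N$ be the tautological bundle over the Grassmannian of oriented $n$-planes in $\R^N$. Put $\fu=\varprojlim_N\fg^{\mathrm{cx}}(E_N)$, taking the limit in each degree and weight. By Proposition~\ref{prop:flat}, evaluation on $1$ is a quasi-isomorphism
\begin{equation}\label{eq:gr}
\gr_m\fu_r\longrightarrow\Big(\varprojlim_N\Omega_c(E_N^{[m]})\otimes P_{m,r}\Big)_{\mathfrak S_m}.
\end{equation}
Here $P_{m,r}$ is the finite-dimensional space spanned by the elements $z\otimes\epsilon_1\cdots\epsilon_m$ satisfying \eqref{eq:weight}, for diagrams with inputs $1,\dots,m$ and no free circles. It is placed in degree $m+(n-3)r$. The tower of forms has surjective maps, and its cohomology stabilizes in each degree. By the Thom isomorphism,
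\begin{equation}\label{eq:thom}
H^{j+n(m-1)}\Big(\varprojlim_N\Omega_c(E_N^{[m]})\Big)\cong H^j(BSO(n)).
\end{equation}
In particular we may choose compatible Thom forms on the $E_N$. They define a cycle $\theta\in\fu_1$.

\begin{theorem}\label{thm:universal}
There is a Maurer--Cartan element $u\in\fu$ with $u_1=\theta$.
\end{theorem}

\begin{proof}
Suppose that $u_1,\dots,u_{r-1}$ solve the equation in weights below $r$. By the Jacobi identity, $o_r=\frac12\sum_{i+j=r}[u_i,u_j]$ is a cycle of degree $-2$. We must show that it is a boundary.

\emph{Odd $n$.} By \eqref{eq:gr} and \eqref{eq:thom}, the group $H^j(BSO(n))$ contributes to the homology of $\gr_m\fu_r$ in degree
\[ m+(n-3)r-n(m-1)-j\equiv 1+j\pmod2. \]
The real cohomology of $BSO(n)$ is concentrated in even degrees. Hence each $\gr_m\fu_r$ has no homology in even degrees. The filtration is finite, so $H_{-2}(\fu_r)=0$.

\emph{Even $n$.} Define
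\[ \res\colon\fu_r\longrightarrow\bigoplus_m\Big(\varprojlim_N\Omega(B_N)\otimes P_{m,r}\Big)_{\mathfrak S_m} \]
to be zero on diagrams with a free circle. On other diagrams, evaluate on $1$ and restrict to the zero section, where all inputs coincide. Give the target the de Rham differential alone. We prove three properties of $\res$.

(a) \emph{It is a chain map.} It commutes with $\partial$, so we need $\res\circ\,\delta=0$. Collisions preserve free circles, so consider a diagram without any. After restriction to the zero section all its collisions have the same form as coefficient, and only the decorated diagrams matter. Fix $i$ in \eqref{eq:delta} and consider $\sum_{j\ne i}(c_{ij}-c_{ji})$.

Let $\alpha$ be an arc from $j$ to $k$, with $j,k\ne i$ and possibly $j=k$. Both $c_{ij}$ and $c_{ki}$ produce the diagram obtained by reconnecting $i$ with a point of $\alpha$ and forgetting the two junctions. In $c_{ij}$ the decoration of $\alpha$ is multiplied onto the end of the arc arriving at $i$. In $c_{ki}$ it is multiplied onto the start of the arc leaving $i$. These agree by balance at $i$, so the two terms cancel. The only remaining terms are $c_{ij}$ for an arc from $j$ to $i$ and $c_{ki}$ for an arc from $i$ to $k$. Each closes that arc into a free circle, and is therefore killed by $\res$.

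(b) \emph{It vanishes on brackets.} Consider $a\circ_qb$ with $q\ge1$. Where all its inputs coincide, so do those of $b$. By the convex hull condition, the realizations of $b$ are then constant at that point. Thus the chain $a$ is pulled back along a map that is independent of the $q$ scanning parameters. After evaluation on $1$, the integrand has no component along these parameters, and the integral vanishes.

(c) \emph{It is injective on homology.} Under \eqref{eq:thom}, restriction to the zero section is multiplication by $e^{m-1}$, where $e$ is the Euler class. This is injective because
\[ H^*(BSO(n))=\R[p_1,\dots,p_{n/2-1},e]. \]
Taking $\mathfrak S_m$-coinvariants is exact, so $\res$ is injective on the homology of each $\gr_m\fu_r$. Let $x$ be a cycle with at most $m$ inputs and with $\res x$ exact. The target is a direct sum of complexes, so the top component of $\res x$ is exact. Hence $x$ is exact in $\gr_m\fu_r$, and is homologous to a cycle with fewer inputs. Induction on $m$ shows that $x$ is exact.

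By (b) we have $\res o_r=0$, so $o_r$ is a boundary by (c).
\end{proof}

\subsection{Existence of local lifts}

\begin{theorem}\label{thm:lift}
A solution $u$ as in Theorem~\ref{thm:universal} determines a gauge class of local lifts for $M$, natural under orientation-preserving diffeomorphisms. Any two local pre-Calabi--Yau lifts are gauge equivalent, and each is the image of a local lift.
\end{theorem}

\begin{proof}
Pull $u$ back to $\fg(TM)$ along a classifying bundle map $TM\to E_N$. Any two such maps are homotopic for large $N$, so the gauge class is well defined by Proposition~\ref{prop:concordance}. By Proposition~\ref{prop:tangent} and the Goldman--Millson theorem, it comes from a unique gauge class in $\fg(\TT M)$. The term of weight one is homologous to $\theta$, since this holds at $\tau=0$. Neither $\fg(\TT M)$ nor its restriction map depends on a metric, which gives naturality.

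We have $\fg_r^{\mathrm{disc}}=\gr_{r+1}\fg_r$. By Propositions~\ref{prop:flat} and~\ref{prop:tangent} and the Thom isomorphism, the homology of $\fg_r^{\mathrm{disc}}(\TT M)$ lies in degrees at most
\[ (r+1)+(n-3)r-nr=1-2r. \]
Two local pre-Calabi--Yau lifts agree in weight one after a gauge transformation. If they agree below weight $r\ge2$, their difference in weight $r$ is a cycle of degree $-1$, hence a boundary. A gauge transformation of weight $r$ removes it, and the product of these transformations converges. Finally, gauge transformations lift along the surjection $\fg\to\fg^{\mathrm{disc}}$. So the local lift just constructed can be moved to have any prescribed local pre-Calabi--Yau lift as its disc part.
\end{proof}

\section{Modeling the higher string operations}

We now let a local lift act on loops, extract the operations $\fp_{k,l,g}$, and identify the first two.

\subsection{The operator on collections of loops}
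Take $\cG=M\times M$. In $\cU/\cJ$, the diagrams with at least one input span a differential left ideal. The quotient is the module
\[ \cA=\bigoplus_{l\ge0}\cA_l,\qquad \cA_l=\big(V_l\otimes(\Lambda/[\Lambda,\Lambda])^{\otimes l}\big)_{\mathfrak S_l}, \]
on which $\kappa\,\epsilon_1\cdots\epsilon_m$ acts as $\rec_\kappa\sfs_1\cdots\sfs_m$. Place $\Lambda/[\Lambda,\Lambda]$ in degree $n-3$. The cross product makes $\cA$ a commutative dg algebra. With $W=\cA_1$, multiplication $\Phi\colon\Sym^lW\to\cA_l$ is a quasi-isomorphism by Proposition~\ref{prop:model}.

For $b\in\fg_r(M\times M)$ and $x\in\cA_k$, put
\[ \hat b\,x=\sum_l\hbar^{(r+k-l)/2}(b\cdot x)_l, \]
where the subscript denotes the component in $\cA_l$. If $\hbar$ has weight two and each loop has weight one, then $\hat b$ raises weight by $r$. It has the same degree as $b$.

\begin{proposition}\label{prop:operator}
Let $a$ be a local lift, restricted to a scale $\tau>0$. Then $D=\partial+\sum_r\hat a_r$ is an operator on $\widehat\cA$ with the properties stated in Theorem~\ref{thm:B}(2). For even $y$ in the ideal $\widehat\cA_{\ge1}$ of terms with at least one loop, there is an identity of formal series in $y$,
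\begin{equation}\label{eq:exp}
D(e^{y/\hbar})=\hbar^{-1}\beta(y)\,e^{y/\hbar},\qquad \beta(y)\in\widehat\cA_{\ge1},\quad\beta(0)=0.
\end{equation}
\end{proposition}

\begin{proof}
Consider a term in which a diagram with $m$ inputs and $c$ components is attached to exactly $k$ loops, turning them into $l\ge1$ loops. Untouched loops do not affect the exponent of $\hbar$. Perform first one reconnection on each of the $k$ loops. Each of these merges two components, so $l\le c+m-k$, with equality modulo two. By \eqref{eq:weight}, we have $r=2g+k+l-2$ for an integer $g\ge0$. The exponent of $\hbar$ is therefore $k+g-1$.

Thus $D$ is well defined, and its coefficient of $\hbar^j$ touches at most $j+1$ factors of any product. This is the assertion about order. It also gives \eqref{eq:exp}, with
\[ \beta(y)=\partial y+\sum_{q\ge1}\hbar^{1-q}\,\hat a^{(q)}(y^q)/q!, \]
where $\hat a^{(q)}$ collects the terms that touch all $q$ factors. Exponents of $\hbar$ add under composition, so $b\mapsto\hat b$ is a morphism of dg Lie algebras by Proposition~\ref{prop:algebra}. The Maurer--Cartan equation then gives $D^2=0$. The bound on the size of the reconnections was observed before Proposition~\ref{prop:tangent}.
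\end{proof}

\subsection{The \texorpdfstring{$IBL_\infty$}{IBL-infinity}-structure}
We recall the definitions of \cite{CFL} in terms of generating functions; our $W$ is their $C[1]$. A \emph{series} $\ff$ is a family of linear maps $\ff_{k,l,g}$ from $\Sym^kW$ to $\Sym^lW$, or to $\cA_l$, indexed by $k,l\ge1$ and $g\ge0$. The component $\ff_{k,l,g}$ has weight $2g+k+l-2$. Write
\[ \ff(v)=\sum\hbar^g\,\ff_{k,l,g}(v^k)/k!, \]
where $v$ is an even element of $W$ with coefficients in an auxiliary supercommutative algebra. An odd series $\fp$ with values in $\Sym W$ and an even series $\ff$ define $\hbar$-linear operators by
\[ \hat\fp(e^{v/\hbar})=\hbar^{-1}\fp(v)\,e^{v/\hbar},\qquad e^{\ff}(e^{v/\hbar})=e^{\ff(v)/\hbar}, \]
read term by term in $v$. An \emph{$IBL_\infty$-structure of degree $n-3$} is a series $\fp$ such that $\hat\fp$ has degree $-1$ and square zero. A \emph{morphism} is a chain map of degree zero of the form $e^\ff$. The next proof adapts the usual homotopy transfer argument to the target $\cA$, which need not be a free algebra.

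\begin{proposition}\label{prop:transfer}
There are an $IBL_\infty$-structure $\fp$ on $W$ and a series $\ff$ with values in $\cA$ such that
\[ \fp_{1,1,0}=\partial,\qquad \ff_{1,1,0}=\mathrm{id},\qquad De^\ff=e^\ff\hat\fp. \]
Up to isomorphism, $\fp$ depends only on the gauge class of the local lift, and not on $\tau$.
\end{proposition}

\begin{proof}
For any $\fp$ and $\ff$ of the right degrees, put $R=De^\ff-e^\ff\hat\fp$. We first show that there are series $\fq$ and $\fr$ with
\[ \hat\fp^2(e^{v/\hbar})=\hbar^{-1}\fq(v)\,e^{v/\hbar},\qquad R(e^{v/\hbar})=\hbar^{-1}\fr(v)\,e^{\ff(v)/\hbar}. \]
For $De^\ff$ this is \eqref{eq:exp}. For the other terms, note that $w_1\cdots w_l\,e^{v/\hbar}$ is obtained from $e^{v/\hbar}$ by applying the directional derivatives $\hbar\partial_{w_i}$ in the variable $v$. Applied to $e^{\ff(v)/\hbar}$, these derivatives produce a factor with no negative powers of $\hbar$, which handles $e^\ff\hat\fp$. In $\hat\fp^2$, the only term with a factor $\hbar^{-2}$ is $\pm\hbar^{-2}\fp(v)^2e^{v/\hbar}$, and it vanishes because $\fp(v)$ is odd.

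Start with the prescribed terms of weight zero, and suppose that $\fq$ and $\fr$ vanish below weight $r$. In weight $r$, the identities $[\hat\fp,\hat\fp^2]=0$ and $DR+R\hat\fp=-e^\ff\hat\fp^2$ read
\[ [\partial,\fq_r]=0,\qquad [\partial,\fr_r]=-\Phi\fq_r. \]
Adding terms $\fp_r,\ff_r$ of weight $r$ changes $(\fq_r,\fr_r)$ by $([\partial,\fp_r],\,[\partial,\ff_r]-\Phi\fp_r)$. The map
\[ \Phi\colon\Hom(\Sym^kW,\Sym^lW)\to\Hom(\Sym^kW,\cA_l) \]
is a quasi-isomorphism. So $\fq_r$ is exact and can be removed. Then $\fr_r$ is a cycle, and it can be removed by a closed $\fp_r$ and a suitable $\ff_r$. This proves existence.

Different scales give gauge equivalent elements of $\fg(M\times M)$ by Proposition~\ref{prop:concordance}. So consider solutions $(\fp^0,\ff^0)$ and $(\fp^1,\ff^1)$ for gauge equivalent elements. The gauge equivalence gives a Maurer--Cartan element over $\R[t,dt]$, polynomial in each weight, and hence an operator $D$ over $\R[t,dt]$. Repeat the induction over this dg ring, starting in each weight from the linear interpolation of the two solutions. The errors vanish at $t=0,1$. The corrections can be chosen to vanish there too, since $\Phi$ remains a quasi-isomorphism after tensoring with the ideal of forms vanishing at both ends.

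We obtain a family $\fp^t$ joining $\fp^0$ to $\fp^1$, and a family of even series $\mathfrak h^t$ of positive weight, with $\frac{d}{dt}\hat\fp^t=[\hat{\mathfrak h}^t,\hat\fp^t]$. Here $\hat{\mathfrak h}^t$ is defined by the same formula as $\hat\fp$. Its coefficient of $\hbar^j$ has order at most $j+1$, so it satisfies an identity of the form \eqref{eq:exp}, with some $\beta^t$. Solve $\frac{d}{dt}\mathfrak k^t(v)=\beta^t(\mathfrak k^t(v))$ weight by weight, with $\mathfrak k^0(v)=v$. Then $e^{\mathfrak k^t}$ is the flow of $\hat{\mathfrak h}^t$, and $e^{\mathfrak k^1}$ is the required isomorphism.
\end{proof}

\subsection{Comparison}

\subsubsection{The geometric operations}
We use the definitions of \cite{HW}, which are also those of \cite{RT}. The product $\mu_{\mathrm{CS}}$ caps a product of two cycles with the pullback of the Thom class under $(\gamma,\gamma')\mapsto(\gamma(0),\gamma'(0))$, and joins the two loops along the short geodesic. The coproduct $\lambda_{\mathrm{GH}}$ crosses a cycle with $[0,1]$, caps with the pullback under $(t,\gamma)\mapsto(\gamma(0),\gamma(t))$, and cuts the loop in two along the short geodesic.

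Let $\sfe\colon H_*(LM)\to H_*^{S^1}(LM,M)$ be the natural map, and use the same letter on relative homology. The marking map $\sfm$ of \cite{CS2} can be described as follows. Let $Z\to(LM)_h$ be the disc bundle of the circle bundle $LM\times ES^1$. Let $Z_0$ be the union of this circle bundle with the discs over $M_h$. The projection to $LM$ extends to $Z_0$, constant on each such disc, and $\sfm$ is the composite
\[ H_*^{S^1}(LM,M)\cong H_{*+2}(Z,Z_0)\to H_{*+1}(Z_0)\to H_{*+1}(LM). \]
The string bracket is $\sfe\,\mu_{\mathrm{CS}}(\sfm\otimes\sfm)$ and the string cobracket is $(\sfe\otimes\sfe)\lambda_{\mathrm{GH}}\,\sfm$.

\subsubsection{Comparison of brackets and cobrackets}

\begin{theorem}\label{thm:comparison}
Under the isomorphism of Proposition~\ref{prop:model}, the operations induced on homology satisfy
\[ \fp_{2,1,0}(xx')=\pm\,\sfe\,\mu_{\mathrm{CS}}(\sfm x\otimes\sfm x'),\qquad \fp_{1,2,0}(x)=\pm\tfrac12\,(\sfe\otimes\sfe)\lambda_{\mathrm{GH}}(\sfm x). \]
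The last tensor is projected to the symmetric square, and the signs depend only on $n$ and the degrees.
\end{theorem}

\begin{proof}
In weight one, the equation $De^\ff=e^\ff\hat\fp$ says that $\Phi\fp_{2,1,0}$ and $\Phi\fp_{1,2,0}$ are chain homotopic to the parts of $\hat a_1$ that touch two loops and one loop, respectively. We may replace $a_1$ by the homologous cycle $\theta$, which acts as $\frac12\rec_{\omega\otimes z}\sfs_1\sfs_2$.

On two loops, the two ways of distributing the marked points contribute equally, by the symmetry of $\theta$. For even $n$, write $\xi_p,\xi_q$ for the decorations of the loops. In the order in which the joined loop is traversed,
\[ (\xi_1-\xi_2)\xi_p\xi_q=-\xi_p\xi_1\xi_q-\xi_p\xi_q\xi_2, \]
so it is decorated by $-2\xi^3=-\xi$. On one loop, exactly one summand of $z$ survives, and it decorates the outputs by $\pm\xi\otimes\xi$. For all $n$, the two operations are therefore
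\begin{equation}\label{eq:chainops}
\pm\,\mathrm{join}_*\big(\omega\cdot(\sfs x\times\sfs x')\big),\qquad \pm\tfrac12\,\mathrm{cut}_*\big(\omega\cdot\sfs(\sfs x)\big).
\end{equation}
Both are chain maps in the based chains $\sfs x$ and $\sfs x'$. For the second, this holds because the boundary terms of the outer $\sfs$ produce constant loops.

Represent $x$ by a smooth relative cycle in $(L_K)_h$. Then $\sfs x$ is the image of a de Rham cycle in $L_K$, namely the total space of the circle bundle over $x$. The discs added in the definition of $\sfm$ give zero as de Rham chains, since the projection is constant on them. By Step~1 of the proof of Proposition~\ref{prop:model}, we may replace $\sfs x$ by a smooth singular cycle in $L_K$ representing $\sfm x$, and likewise for $x'$. The outer $\sfs$ in \eqref{eq:chainops} is then the product with $[0,1]$.

It remains to compare multiplication by $\omega$ with the cap product. In both cases we have a relative cycle $y$ on a finite polyhedral pair $(P,P_0)$, with a piecewise smooth map to $M\times M$. Subdivide so that the closed simplices meeting the support of $\omega$ form a subcomplex $P'$ on which the short geodesics are defined. Let $\Psi$ be the direct sum of the spaces $\Omega(\sigma)$, over the simplices $\sigma$ of $P'$ not in $P_0$, with the differential given by Stokes' formula. The chains in \eqref{eq:chainops} are images of $\omega\cdot y\in\Psi$.

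Filtering by $\dim\sigma$ and applying the Poincar\'e lemma shows that the simplicial chains of $(P',P'\cap P_0)$ include into $\Psi$ by a quasi-isomorphism. The cycle $\omega\cdot y$ pairs with a closed piecewise smooth relative form $f$ to give $\pm\int_y\omega\wedge f$. The de Rham isomorphism is multiplicative, so $\omega\cdot y$ is homologous, up to sign, to the simplicial cap product of $y$ with the Thom class. Pushing forward by join or cut gives the cycles defining $\mu_{\mathrm{CS}}$ and $\lambda_{\mathrm{GH}}$. Finally, the homotopy in Step~3 of the proof of Proposition~\ref{prop:model} deforms these cycles into $L_K$ and $L_K\times L_K$ for large $K$. Hence their classes in $V_1$ and $V_2$ are their images under $\sfe$ and $\sfe\otimes\sfe$.
\end{proof}

This completes the proof of Theorem~\ref{thm:B}. By \cite[Theorem 1.2(3)]{RT}, the maps $\mu_{\mathrm{CS}}$ and $\lambda_{\mathrm{GH}}$ agree on homology with the coHochschild operations $\mu_\alpha$ and $\lambda_\alpha$ of a sufficiently fine triangulation. The equivariant versions of those two operations are thus the terms of weight one in the structure constructed here.

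\begin{thebibliography}{CFL}

\bibitem[Ba]{Ba} S.~Barannikov, \emph{Noncommutative Batalin--Vilkovisky geometry and matrix integrals}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010).

\bibitem[CS1]{CS1} M.~Chas and D.~Sullivan, \emph{String topology}, arXiv:math/9911159.

\bibitem[CS2]{CS2} M.~Chas and D.~Sullivan, \emph{Closed string operators in topology leading to Lie bialgebras and higher string algebra}, in The legacy of Niels Henrik Abel, Springer, 2004, 771--784.

\bibitem[Ch]{Ch} K.-T.~Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. \textbf{83} (1977).

\bibitem[CFL]{CFL} K.~Cieliebak, K.~Fukaya and J.~Latschev, \emph{Homological algebra related to surfaces with boundary}, Quantum Topol. \textbf{11} (2020).

\bibitem[CL]{CL} K.~Cieliebak and J.~Latschev, \emph{The role of string topology in symplectic field theory}, arXiv:0706.3284.

\bibitem[CV]{CV} K.~Cieliebak and E.~Volkov, \emph{String topology operations under Chen's iterated integrals and homotopy transfer}, arXiv:2607.03782.

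\bibitem[Co]{Co} A.~Connes, \emph{Noncommutative geometry}, Academic Press, 1994.

\bibitem[DR]{DR} V.~Dolgushev and C.~Rogers, \emph{A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras}, J. Algebra \textbf{430} (2015).

\bibitem[FM]{FM} W.~Fulton and R.~MacPherson, \emph{Categorical framework for the study of singular spaces}, Mem. Amer. Math. Soc. \textbf{243} (1981).

\bibitem[GH]{GH} M.~Goresky and N.~Hingston, \emph{Loop products and closed geodesics}, Duke Math. J. \textbf{150} (2009).

\bibitem[HW]{HW} N.~Hingston and N.~Wahl, \emph{Product and coproduct in string topology}, arXiv:1709.06839.

\bibitem[IM]{IM} D.~Iacono and M.~Manetti, \emph{An algebraic proof of Bogomolov--Tian--Todorov theorem}, in Deformation spaces, Vieweg+Teubner, 2010.

\bibitem[Ir]{Ir} K.~Irie, \emph{A chain level Batalin--Vilkovisky structure in string topology via de Rham chains}, arXiv:1404.0153.

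\bibitem[JF]{JF} T.~Johnson-Freyd, \emph{Tree- versus graph-level quasilocal Poincar\'e duality on $S^1$}, arXiv:1412.4664.

\bibitem[KW]{KW} A.~Khoroshkin and T.~Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem[KTV]{KTV} M.~Kontsevich, A.~Takeda and Y.~Vlassopoulos, \emph{Pre-Calabi--Yau algebras and topological quantum field theories}, arXiv:2112.14667.

\bibitem[NW]{NW} F.~Naef and T.~Willwacher, \emph{String topology and configuration spaces of two points}, arXiv:1911.06202.

\bibitem[RT]{RT} M.~Rivera and A.~Takeda, \emph{String topology via the coHochschild complex and local intersections}, arXiv:2508.15684.

\bibitem[Su]{Su} D.~Sullivan, \emph{String topology: background and present state}, arXiv:0710.4141.

\bibitem[Wa]{Wa} Y.~Wang, \emph{A cocyclic construction of $S^1$-equivariant homology and application to string topology}, J. Noncommut. Geom. \textbf{18} (2024), 953--993.

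\end{thebibliography}

\end{document}
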